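\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cube}{\{0,1\}^d}
\newcommand{\vopt}{v_{\mathrm{opt}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\RF}{\mbox{\textsc{Random-Facet}}}
\newcommand{\RE}{\mbox{\textsc{Random-Edge}}}

\title{Sharper Bounds for the Random-Edge Simplex Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the expected number of pivot steps of \RE\ on a simple
$d$-polytope with $n$ vertices is $O(n\log d/d)$, and that linear
programs attain this order of magnitude. For combinatorial $d$-cubes
with an abstract objective function, we lower the best known upper bound
from about $1.80^d$ to $O(d\log d\cdot 1.25^d)$. We also construct
abstract objective functions on the $d$-cube that force $2^{\Omega(d)}$
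steps in expectation; the previous lower bound was
$2^{\Omega(\sqrt{d\log d})}$. The worst-case complexity of \RE\ on
abstract cubes is therefore $2^{\Theta(d)}$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{simplex method} \cite{Dan} solves a linear program by walking
along improving edges of the feasible region. Under the usual
boundedness and non-degeneracy assumptions, this region is a simple
polytope, and the objective function orients its graph in such a way
that there is no directed cycle and every nonempty face has exactly one
sink. An orientation with these two properties is an \emph{acyclic
unique sink orientation} (AUSO). A function on the vertices that induces
an AUSO, whether it is linear or not, is an \emph{abstract objective
function}.

How long the walk takes depends on the \emph{pivot rule} that picks the
next edge. Beginning with the example of Klee and Minty \cite{KM}, one
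deterministic rule after another has been shown to need exponentially
many steps. Randomization does better: the rule \RF\ of Kalai \cite{Kal}
and of Matou\v{s}ek, Sharir and Welzl \cite{MSW} is subexponential in
expectation. On an AUSO of the $d$-cube, it visits an expected number of
at most $e^{2\sqrt d}$ vertices \cite{Gae}, and a recent variant improves
the constant in the exponent \cite{HZ26}.

The simplest randomized rule is \RE, which leaves the current vertex
along a uniformly random improving edge. It has been analyzed in detail
on special polytopes, among them 3-polytopes \cite{KMSZ}, Klee--Minty
cubes \cite{BP}, and $d$-polytopes with $d+2$ facets (see \cite{Mil} and
the references there). Friedmann, Hansen and Zwick \cite{FHZ} proved that
it can be superpolynomial on linear programs. General upper bounds start
with G\"artner and Kaibel \cite{GK}, who obtained $13n/\sqrt d$ for every
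AUSO of a simple $d$-polytope with $n$ vertices. We know of no later
improvement of that bound.

More has happened for cubes. The main result of \cite{GK} is an upper
bound of $O(2^d/d^t)$ for every fixed $t$, and Hansen, Paterson and Zwick
\cite{HPZ} reduced this to about $1.80^d$. In the other direction,
Matou\v{s}ek and Szab\'o \cite{MS} found AUSOs of the $d$-cube on which
\RE\ takes $2^{\Omega(d^{1/3})}$ steps, and Hansen and Zwick \cite{HZ16}
raised this to $2^{\Omega(\sqrt{d\log d})}$. These results leave open
whether \RE\ has a subexponential upper bound on abstract cubes, a
question stated for example in \cite{GT}.

In the first part of this paper, we determine the correct order of the
bound for general polytopes. We replace $13n/\sqrt d$ by
$e\,nH_{d+1}/(d+1)$, where $H_k=1+\frac12+\dots+\frac1k$
(Theorem~\ref{thm:general}), and we give linear programs that come
asymptotically within a factor of $e$ of this value
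(Theorem~\ref{thm:tight}).

The second part is about cubes. An entropy argument yields the upper
bound $4d(2+\ln d)(5/4)^d$ (Theorem~\ref{thm:cube}). We then show that
the exponential form of this bound cannot be avoided: there is a constant
$c>1$ such that, for all large $d$, \RE\ needs an expected number of at
least $c^d$ steps on some AUSO of the $d$-cube
(Theorem~\ref{thm:lower}). This answers the above question in the
negative.

\section{A Tight Bound for General Polytopes}
\label{sec:general}

Let $D=(V,A)$ be an AUSO of a simple $d$-polytope with $n$ vertices, and
let $\vopt$ be its sink. We fix an injective function
$\varphi:V\to\R$ that decreases along every arc; its minimum is attained
at $\vopt$. We write $k(v)$ for the outdegree of $v$, and $T(v)$ for the
expected number of pivot steps that \RE\ takes from $v$ to $\vopt$. (The
expected number of visited vertices, which is the quantity counted in
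\cite{GK}, is $T(v)+1$.)

Let $h_k$ be the number of vertices of outdegree $k$. These numbers do
not depend on the AUSO; they form the \emph{$h$-vector} of the polytope.
By the Dehn--Sommerville equations and Stanley's part of the $g$-theorem
(see \cite{Sta} and \cite[Sect.~8.3, 8.6]{Zie}),
\begin{equation}
  \label{eq:h}
  h_k=h_{d-k}\quad(0\le k\le d)
  \qquad\text{and}\qquad
  h_0\le h_1\le\dots\le h_{\lfloor d/2\rfloor}\ .
\end{equation}

We take two ideas from \cite{GK}: progress is measured by the
out-neighbors that a step passes over in the $\varphi$-order, and
\eqref{eq:h} limits the number of vertices of small outdegree. We let the
value of a vertex depend on its outdegree, as was done for 3-polytopes
in \cite{KMSZ}. What makes this work in all dimensions is an additional
logarithmic term, which rewards the walk for moving to a vertex of larger
outdegree.

\begin{lemma}
  \label{lem:potential}
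  Every vertex $v$ satisfies
  \[
  T(v)\ \le\ \Phi(v)\ :=\
  e\sum_{u\,:\,\varphi(u)<\varphi(v)}\frac1{k(u)+1}\ -\ \ln\big(k(v)+1\big)\ .
  \]
\end{lemma}

\begin{proof}
  We use induction along increasing $\varphi$, starting with
  $T(\vopt)=\Phi(\vopt)=0$. Let $v\ne\vopt$ have the out-neighbors
  $u_1,\dots,u_k$, where $\varphi(u_1)<\dots<\varphi(u_k)$, and put
  $k_i:=k(u_i)$. The vertices $u_i,\dots,u_k$ contribute to the sum in
  $\Phi(v)$, but not to the one in $\Phi(u_i)$. Hence
  \[
  \Phi(v)-\Phi(u_i)\ \ge\ \sum_{l=i}^k\frac e{k_l+1}+\ln\frac{k_i+1}{k+1}\ .
  \]
  We average over $i$ and apply $y\ge1+\ln y$ with $y=ei/(k_i+1)$:
  \begin{align*}
    \Phi(v)-\frac1k\sum_{i=1}^k\Phi(u_i)
    \ &\ge\ \frac1k\sum_{i=1}^k\Big(\frac{ei}{k_i+1}+\ln\frac{k_i+1}{k+1}\Big)\\
    &\ge\ \frac1k\sum_{i=1}^k\Big(2+\ln\frac i{k+1}\Big)
    \ =\ 2-\frac1k\ln\frac{(k+1)^k}{k!}\ .
  \end{align*}
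  As in P\'olya's proof of Carleman's inequality, we now use
  $(k+1)^k/k!=\prod_{i=1}^k(1+1/i)^i\le e^k$. It shows that the last
  expression is at least $1$, so that
  \[
  T(v)\ =\ 1+\frac1k\sum_{i=1}^kT(u_i)
  \ \le\ 1+\frac1k\sum_{i=1}^k\Phi(u_i)\ \le\ \Phi(v)\ .\qedhere
  \]
\end{proof}

In particular, $T(v)\le e\sum_{k=0}^dh_k/(k+1)$. By the symmetry
in~\eqref{eq:h}, the sum equals $\sum_kh_kb_k$, where
\[
b_k\ :=\ \frac12\Big(\frac1{k+1}+\frac1{d-k+1}\Big)
\ =\ \frac{d+2}{2(k+1)(d-k+1)}\ .
\]
As functions of $|k-d/2|$, the numbers $b_k$ are increasing and the
numbers $h_k$ are nonincreasing. Thus $(h_i-h_j)(b_i-b_j)\le0$ for all
$i,j$, and summation over all pairs gives
\[
(d+1)\sum_{k=0}^dh_kb_k\ \le\ \sum_{k=0}^dh_k\cdot\sum_{k=0}^db_k\ =\ nH_{d+1}\ .
\]
This establishes our first bound.

\begin{theorem}
  \label{thm:general}
  For every AUSO of a simple $d$-polytope with $n$ vertices and every
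  start vertex, \RE\ takes an expected number of at most
  \[
  e\cdot\frac{H_{d+1}}{d+1}\cdot n
  \]
  pivot steps.
\end{theorem}

The logarithmic factor is needed, even for linear objective functions and
for $n$ arbitrarily large compared with $d$. The examples are deformed
products, in the sense of Amenta and Ziegler \cite{AZ}, of a simplex and
a polygon.

\begin{theorem}
  \label{thm:tight}
  For all $d\ge3$ and $m\ge1$, there are a simple $d$-polytope with
  $n=(m+2)(d-1)$ vertices, a linear objective function that is
  non-constant on every edge, and a start vertex from which \RE\ takes an
  expected number of at least
  \[
  m(H_d-1)\ =\ \frac m{m+2}\cdot\frac{H_d-1}{d-1}\cdot n
  \]
  pivot steps.
\end{theorem}

\begin{proof}
  For $1\le l\le m$ and $1\le i\le d-1$, choose $c_{l,i}$ independently
  and uniformly from the interval $(l,l+1)$. On the $(d-2)$-simplex
  $\Delta=\{y\in\R^{d-1}:y\ge0,\ \sum_iy_i=1\}$, the linear functions
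  $c_l(y):=\sum_ic_{l,i}y_i$ satisfy $1<c_1(y)<\dots<c_m(y)<m+1$. Let $P$
  consist of all $(y,x,z)\in\Delta\times\R^2$ with
  \[
  \sum_{a\le l}\big(x-c_a(y)\big)-\sum_{a>l}\big(x-c_a(y)\big)
  \ \le\ z\ \le\ m^2\qquad(0\le l\le m)\ .
  \]
  For fixed $y$, these inequalities say that
  $\sum_a|x-c_a(y)|\le z\le m^2$. They define an $(m+2)$-gon, whose
  vertices have the $x$-coordinates
  \[
  \bar c(y)-m\ <\ c_1(y)\ <\ \dots\ <\ c_m(y)\ <\ \bar c(y)+m\ ,
  \qquad \bar c:=\tfrac1m\textstyle\sum_ac_a\ .
  \]
  Which inequalities are tight at which of these vertices does not depend
  on $y$. Therefore $P$ is combinatorially the product of $\Delta$ and an
  $(m+2)$-gon, a simple $d$-polytope. We denote its vertices by $(l,i)$,
  where $i$ is a vertex of $\Delta$ and the \emph{layer}
  $l\in\{0,\dots,m+1\}$ is the position in the above list.

  We minimize $x$, which almost surely is non-constant on every edge, and
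  we start at $(m,1)$. For $1\le l\le m$, the out-neighbors of $(l,i)$
  are $(l-1,i)$ and the vertices $(l,i')$ with $c_{l,i'}<c_{l,i}$. So the
  walk passes through each of the layers $m,\dots,1$. From the $r$-th
  lowest vertex of such a layer, the expected number $t_r$ of steps until
  it enters the next layer satisfies $t_r=1+\frac1r\sum_{j=1}^{r-1}t_j$.
  Since $\sum_{j=1}^{r-1}H_j=r(H_r-1)$, we get $t_r=H_r$.

  The index $i$ with which the walk enters layer $l$ is independent of
  $c_{l,1},\dots,c_{l,d-1}$. The rank $r$ of the entry vertex is
  therefore uniform in $\{1,\dots,d-1\}$, and the layer contributes
  \[
  \frac1{d-1}\sum_{r=1}^{d-1}H_r\ =\ \frac d{d-1}(H_d-1)\ >\ H_d-1
  \]
  steps on average over the walk and the numbers $c_{l,i}$. Summing over
  the $m$ layers, we see that some choice of these numbers has the
  claimed properties.
\end{proof}

\section{An Upper Bound for Cubes}
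\label{sec:upper}

From now on, $V=\cube$ is the vertex set of the $d$-cube, $d\ge1$, so
that $h_k=\binom dk$. In Section~\ref{sec:general}, a vertex of outdegree
$k$ was charged $e/(k+1)$. On the cube, we will reduce this charge to
$4^{-k}$, up to a factor polynomial in $d$.

The number $4$ comes from the edge-isoperimetric inequality. A set $B$ of
cube vertices spans at most $\frac12|B|\log_2|B|$ edges. If its vertices
have on average $k$ out-neighbors within $B$, then $|B|\ge4^k$. Since
\RE\ does not visit all vertices with the same probability, we need a
weighted form of this fact. Its proof starts like the well-known entropy
proof of the unweighted one, namely with Han's inequality \cite{Han}.

\begin{lemma}
  \label{lem:entropy}
  Let $A$ be the arc set of an orientation of the cube, let
  $B\subseteq\cube$ be nonempty, and let $q:B\to(0,\infty)$ have total
  weight $q(B)$. Then
  \[
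  \sum_{\substack{(u,v)\in A\\ u,v\in B}}q(u)\Big(2+\ln\frac{q(v)}{q(u)}\Big)
  \ \le\ \sum_{v\in B}q(v)\log_2\frac{q(B)}{q(v)}\ .
  \]
\end{lemma}

\begin{proof}
  Let $X=(X_1,\dots,X_d)$ be a random vertex of $B$ with distribution
  $q/q(B)$, and let $\Ent$ denote Shannon entropy in bits. The right-hand
  side of the claim is $q(B)\Ent(X)$. By the chain rule, and because
  conditioning does not increase entropy,
  \[
  q(B)\Ent(X)\ \ge\ q(B)\sum_{j=1}^d\Ent\big(X_j\,\big|\,(X_i)_{i\ne j}\big)
  \ =\ \sum_{\substack{(u,v)\in A\\ u,v\in B}}\Psi\big(q(u),q(v)\big)\ ,
  \]
  where $\Psi(a,b):=a\log_2\frac{a+b}a+b\log_2\frac{a+b}b$. For the
  equality, note that fixing all coordinates but one singles out an edge,
  and that an edge with an end outside $B$ contributes zero.

  It remains to show $\Psi(a,b)\ge a(2+x)$ for $x=\ln(b/a)$. We have
  $\Psi(a,b)=af(x)/\ln2$, where
  \[
  f(x)=\ln(1+e^x)+e^x\ln(1+e^{-x})\ ,\qquad f'(x)=e^x\ln(1+e^{-x})\ .
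  \]
  As $\ln(1+y)/y$ is decreasing for $y>0$, the derivative $f'$ is
  increasing. Thus $f$ is convex, and $f(x)\ge f(0)+xf'(0)=(2+x)\ln2$.
\end{proof}

The logarithms on the left-hand side telescope along a path. To exploit
this, we take as weights the probabilities with which \RE\ uses the arcs.

\begin{lemma}
  \label{lem:four}
  For every AUSO $D=(V,A)$ of the $d$-cube and every start vertex $v_0$,
  \[
  T(v_0)\ \le\ 4d(2+\ln d)\,W\ ,\qquad\text{where}\quad
  W:=\sum_{v\in V}4^{-k(v)}\ .
  \]
\end{lemma}

\begin{proof}
  Let $\pi$ be the random path of \RE\ from $v_0$, and let $U$ be the set
  of vertices reachable from $v_0$. All sums in this proof range over
  vertices in $U$ or over arcs between them. We define
  \[
  q(v):=\frac{\mathbb{P}[v\in\pi]}{k(v)}\quad(v\in U\setminus\{\vopt\})\ ,
  \qquad q(\vopt):=1\ ,\qquad Q:=\sum_vq(v)\ .
  \]
  Then $0<q\le1$, and $\pi$ uses an arc $(u,v)$ with probability $q(u)$.
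  Consequently,
  \begin{equation}
    \label{eq:TQ}
    T(v_0)\ =\ \sum_{(u,v)}q(u)\ =\ \sum_vk(v)q(v)\ \le\ dQ\ .
  \end{equation}
  The sum of $\ln(q(v)/q(u))$ over the arcs $(u,v)$ of $\pi$ always equals
  $\ln(1/q(v_0))\ge0$. Taking expectations, and writing
  $\ell(u,v):=q(u)\big(2+\ln(q(v)/q(u))\big)$, we obtain
  \begin{equation}
    \label{eq:total}
    \sum_{(u,v)}\ell(u,v)\ \ge\ 2\sum_vk(v)q(v)\ .
  \end{equation}

  Put $L:=1+\ln d$. We scan $U$ in the order of decreasing $\varphi$ and
  cut it into \emph{blocks}, closing a block as soon as its $q$-weight is
  at least $L$. Every block has weight less than $L+1$, and every block
  except possibly the last has weight at least $L$. So there are at most
  $Q/L+1$ blocks. An arc is \emph{inner} if its ends lie in the same
  block, and \emph{crossing} otherwise. Lemma~\ref{lem:entropy}, applied
  to each block, gives
  \begin{equation}
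    \label{eq:inner}
    \sum_{(u,v)\text{ inner}}\ell(u,v)\ \le\ \sum_vq(v)\log_2\frac{L+1}{q(v)}\ .
  \end{equation}

  The path $\pi$ never returns to a block it has left, so it contains at
  most $Q/L$ crossing arcs. Hence the sum of $q(u)$ over all crossing arcs
  $(u,v)$ is at most $Q/L$. The inequality $\ln y\le\ln d-1+y/d$ shows
  that $\ell(u,v)\le Lq(u)+q(v)/d$. Since at most $d$ arcs enter any
  vertex, it follows that
  \begin{equation}
    \label{eq:cross}
    \sum_{(u,v)\text{ crossing}}\ell(u,v)\ \le\ L\cdot\frac QL+\frac1d\cdot dQ\ =\ 2Q\ .
  \end{equation}

  We combine \eqref{eq:total}, \eqref{eq:inner} and \eqref{eq:cross}, and
  then apply Jensen's inequality with the weights $q(v)/Q$:
  \[
  0\ \le\ \sum_vq(v)\log_2\frac{4(L+1)\,4^{-k(v)}}{q(v)}
  \ \le\ Q\log_2\frac{4(L+1)W}Q\ .
  \]
  Therefore $Q\le4(L+1)W=4(2+\ln d)W$, and \eqref{eq:TQ} completes the
  proof.
\end{proof}

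Since $W=\sum_{k=0}^d\binom dk4^{-k}=(5/4)^d$, we arrive at the main
upper bound.

\begin{theorem}
  \label{thm:cube}
  For every AUSO of the $d$-cube and every start vertex, \RE\ takes an
  expected number of at most
  \[
  4d(2+\ln d)\cdot\Big(\frac54\Big)^d
  \]
  pivot steps.
\end{theorem}

\section{A Lower Bound for Cubes}
\label{sec:lower}

We say that a vertex $v$ of an oriented cube \emph{points to}
$z\in\cube$ if its outgoing edges are exactly those in the directions $j$
with $v_j\ne z_j$. As long as \RE\ moves among vertices that point to the
same \emph{target} $z$, it corrects the coordinates that differ from $z$
in random order. Our plan is to replace the target by a new one whenever
the walk has made a certain amount of progress, and to do this
exponentially often.

The orientations in \cite{MS,HZ16} are built recursively, using the
product and reorientation operations of Schurr and Szab\'o \cite{SS}. We
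proceed differently. We prescribe the edges only at those vertices that
the walk is likely to see, and we complete the orientation afterwards.

\subsection{The General Construction}
\label{subsec:extension}

Partial orientations without an obvious defect can fail to extend to an
AUSO, already in dimension three \cite{AF}. The following condition turns
out to be sufficient.

\begin{definition}[separated sets]
  Sets $R_1,\dots,R_N\subseteq\cube$ are \emph{separated} with respect to
  targets $z^1,\dots,z^N\in\cube$ if, for all $s<t$, all $u\in R_s$ and
  all $v\in R_t$, there is a coordinate $i$ with
  \[
  u_i=1\qquad\text{and}\qquad v_i=z^s_i=z^t_i=0\ .
  \]
\end{definition}

Separated sets are pairwise disjoint. To complete the orientation, we use
contractions. Let $0<\gamma<1$. We call a map from $\R^d$ to $\R$ or to
$\R^d$ a \emph{monotone $\gamma$-contraction} if it preserves the
coordinatewise order and is $\gamma$-Lipschitz in the maximum norm. Given
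monotone $\gamma$-contractions $F_{j,b}:\R^d\to\R$ for $1\le j\le d$ and
$b\in\{0,1\}$, every vertex $w$ defines a monotone $\gamma$-contraction
\[
F_w\ :=\ (F_{1,w_1},\dots,F_{d,w_d})\ :\ \R^d\to\R^d\ .
\]
By Banach's theorem, $F_w$ has a unique fixed point $x(w)$, and its
iterates converge to $x(w)$ from any starting point. For $x\in\R^d$, let
$\beta(x)\in\cube$ be given by
\[
\beta_j(x)=1\quad:\Longleftrightarrow\quad F_{j,1}(x)>F_{j,0}(x)\ .
\]
The next lemma is the standard strategy improvement argument from
discounted dynamic programming \cite{Den}, which also underlies the known
connection between stochastic games and AUSOs (see, e.g., \cite{Lud}). We
include a proof of the form that we need.

\begin{lemma}
  \label{lem:strategy}
  There is an AUSO of the $d$-cube in which every vertex $w$ points to
  $\beta(x(w))$.
\end{lemma}

\begin{proof}
  Let $\sigma(w)$ be the sum of the coordinates of $x(w)$. Consider
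  vertices $w,w'$ that differ only in coordinate $j$. The vector
  $F_{w'}(x(w))-x(w)$ vanishes outside coordinate $j$, where it equals
  \[
  \delta\ :=\ F_{j,w'_j}(x(w))-F_{j,w_j}(x(w))\ .
  \]
  If $\delta>0$, then by monotonicity the iterates of $F_{w'}$ from $x(w)$
  form a nondecreasing sequence. Its first step is nonzero and its limit
  is $x(w')$, so $\sigma(w')>\sigma(w)$. In the same way, $\delta<0$
  implies $\sigma(w')<\sigma(w)$, and $\delta=0$ implies $x(w')=x(w)$.

  Now direct every edge towards the end with the larger value of $\sigma$,
  and in case of a tie towards the end with fewer ones. This orientation
  is acyclic, since the pair $(\sigma(w),-\sum_iw_i)$ increases
  lexicographically along every arc. The edge between $w$ and $w'$ leaves
  $w$ if and only if either $\delta>0$, or $\delta=0$ and $w_j=1$. This is
  equivalent to $w_j\ne\beta_j(x(w))$, so $w$ points to $\beta(x(w))$.

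  Finally, take a face with the set $J$ of free coordinates and with fixed
  values $b_j$ for $j\notin J$. It has a sink, by acyclicity. Any sink $w$
  of the face satisfies $w_j=\beta_j(x(w))$ for all $j\in J$. Hence $x(w)$
  is a fixed point of the map $G$ with
  \[
  G_j:=\max\{F_{j,0},F_{j,1}\}\quad(j\in J)\ ,\qquad
  G_j:=F_{j,b_j}\quad(j\notin J)\ .
  \]
  This map is $\gamma$-Lipschitz and thus has only one fixed point
  $x^\star$. So $w_j=\beta_j(x^\star)$ for all $j\in J$, which
  determines~$w$.
\end{proof}

The maps $F_{j,b}$ may be as complicated as we like. We can therefore
specify them at exponentially many points and interpolate, using a
one-sided version of McShane's extension formula for Lipschitz functions
\cite{McS}.

\begin{lemma}
  \label{lem:extension}
  If $R_1,\dots,R_N$ are separated with respect to $z^1,\dots,z^N$, then
  there is an AUSO of the $d$-cube in which, for every $t$, all vertices
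  of $R_t$ point to $z^t$.
\end{lemma}

\begin{proof}
  We may assume that some $R_t$ is nonempty. Define numbers $a^t_{j,b}$ by
  \[
  \big(a^t_{j,0},\,a^t_{j,1}\big)\ :=\
  \begin{cases}
    (2t+3,\ 2t) & \text{if } z^t_j=0\ ,\\
    (2t+1,\ 2t+2) & \text{if } z^t_j=1\ .
  \end{cases}
  \]
  In both cases, the entry with $b=z^t_j$ is the strictly larger one. For
  $s<t$ and all $j,b$, we have
  \begin{equation}
    \label{eq:cost}
    0\ \le\ a^t_{j,b}-a^s_{j,b}\ \le\ 2(t-s)+2\ .
  \end{equation}
  To $v\in R_t$ we assign the point $y(v)\in\R^d$ with
  $y_j(v):=a^t_{j,v_j}$. If $s<t$, $u\in R_s$ and $v\in R_t$, then the
  coordinate provided by separation shows that
  \begin{equation}
    \label{eq:gain}
    \max_i\big(y_i(v)-y_i(u)\big)\ \ge\ 2(t-s)+3\ .
  \end{equation}
  Let $\gamma:=1-1/(2N+1)$. Since $2(t-s)+3\le2N+1$, we have
  \begin{equation}
    \label{eq:gamma}
    \gamma\big(2(t-s)+3\big)\ \ge\ 2(t-s)+2\ .
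  \end{equation}
  We now set
  \[
  F_{j,b}(x)\ :=\ \max_{1\le t\le N,\ v\in R_t}
  \Big(a^t_{j,b}-\gamma\max\big\{0,\ \max_i\,(y_i(v)-x_i)\big\}\Big)\ .
  \]
  Each term of the outer maximum is a monotone $\gamma$-contraction, and
  hence so is $F_{j,b}$.

  Let $u\in R_s$. We claim that $F_{j,b}(y(u))=a^s_{j,b}$ for all $j,b$.
  The term with $v=u$ has exactly this value. A term with $t\le s$ is at
  most $a^t_{j,b}\le a^s_{j,b}$, by~\eqref{eq:cost}. A term with $t>s$ is
  at most $a^t_{j,b}-2(t-s)-2$ by \eqref{eq:gain} and \eqref{eq:gamma},
  and this is at most $a^s_{j,b}$, again by~\eqref{eq:cost}.

  The claim gives $F_u(y(u))=y(u)$, that is, $x(u)=y(u)$. It also gives
  $\beta(y(u))=z^s$. So $u$ points to $z^s$ in the AUSO of
  Lemma~\ref{lem:strategy}.
\end{proof}

\subsection{Application to Random-Edge}
\label{subsec:chase}

It remains to find exponentially many separated sets that the walk is
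likely to traverse one after the other. We make no attempt to optimize
the constants. Our only probabilistic tool is Hoeffding's inequality
\cite{Hoe}: the average of $m$ independent random variables with values
in $[0,1]$ exceeds its mean by $\varepsilon$ or more with probability at
most $\exp(-2\varepsilon^2m)$, and the same holds for deviations below
the mean.

Let $d$ be large, and put
\[
N\ :=\ \big\lceil3\exp(d/10^6)\big\rceil\ .
\]
Given $z^0,\dots,z^N\in\cube$ and $1\le s<t\le N$, we define a set of
coordinates by
\[
K_{s,t}\ :=\
\begin{cases}
  \{j: z^{s-1}_j=1,\ z^s_j=z^t_j=0\} & \text{if } t=s+1\ ,\\
  \{j: z^{s-1}_j=1,\ z^s_j=z^{t-2}_j=z^{t-1}_j=z^t_j=0\} & \text{if } t\ge s+2\ .
\end{cases}
\]
Membership of $j$ in $K_{s,t}$ prescribes at most five bits, and it does
so without contradiction. If the $z^t$ are independent and uniformly
random, then $|K_{s,t}|$ is thus binomially distributed with mean at
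least $d/32$. It is smaller than $d/40$ with probability at most
$\exp(-2d/160^2)=\exp(-d/12800)$. As $N^2\exp(-d/12800)<1$ for large $d$,
we can fix $z^0,\dots,z^N$ such that
\begin{equation}
  \label{eq:large}
  |K|\ \ge\ d/40\qquad\text{for all } K\in\K:=\{K_{s,t}:1\le s<t\le N\}\ .
\end{equation}

Let $\mu(v,K):=\frac1{|K|}\sum_{j\in K}v_j$ be the density of ones of $v$
on $K$. With the thresholds $\theta_{s,s+1}:=1/8$ and
$\theta_{s,t}:=1/16$ for $t\ge s+2$, we let $R_t$ ($1\le t\le N$) be the
set of all vertices $v$ that satisfy
\begin{align}
  \mu(v,K_{s,t})\ &\le\ \theta_{s,t}\qquad\text{for all $s$ with } 1\le s<t\ ,\label{eq:past}\\
  \mu(v,K_{t,r})\ &>\ \theta_{t,r}\qquad\text{for all $r$ with } t<r\le N\ .\label{eq:future}
\end{align}
These sets are separated with respect to $z^1,\dots,z^N$. Indeed, if
$s<t$, $u\in R_s$ and $v\in R_t$, then
$\mu(u,K_{s,t})>\theta_{s,t}\ge\mu(v,K_{s,t})$. So some $i\in K_{s,t}$ has
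$u_i=1$ and $v_i=0$, and both $z^s$ and $z^t$ vanish on $K_{s,t}$. For the
rest of the section, \RE\ runs on an AUSO supplied by
Lemma~\ref{lem:extension}.

The set $K_{t,t+1}$ serves as a clock. The walk enters $R_t$ with many
ones on this set, and it moves on to $R_{t+1}$ when their density has
dropped to $1/8$. By then it should be close to $z^t$ in the following
sense.

\begin{definition}[$t$-ready]
  A vertex $v$ is \emph{$t$-ready} if $v\in R_t$ and if, for every
  $K\in\K$, it differs from $z^{t-1}$ in at most $0.21\,|K|$ of the
  coordinates in $K$.
\end{definition}

\begin{lemma}
  \label{lem:phase}
  Let $1\le t<N$, and start \RE\ at a $t$-ready vertex $v$. With
  probability at least $1-2N^2\exp(-d/200000)$, the walk leaves $R_t$, and
  its first vertex outside $R_t$ is $(t+1)$-ready.
\end{lemma}

\begin{proof}
  Choose $\xi_1,\dots,\xi_d$ independently and uniformly from $(0,1)$. For
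  $0\le\lambda\le1$, let $v(\lambda)$ arise from $v$ by setting every
  coordinate $j$ with $\xi_j\le\lambda$ to $z^t_j$. As $\lambda$ grows,
  the coordinates in which $v$ differs from $z^t$ are corrected one at a
  time, in uniformly random order. All vertices of $R_t$ point to $z^t$.
  Up to and including its first vertex outside $R_t$, this path therefore
  has the same distribution as the path of \RE.

  For $K\in\K$, let $\delta_K(\lambda)$ be the fraction of coordinates in
  $K$ in which $v(\lambda)$ differs from $z^t$. This function is
  nonincreasing in $\lambda$, and it equals $\mu(v(\lambda),K)$ if $z^t$
  vanishes on $K$. For fixed $\lambda$, it is an average of $|K|$
  independent indicator variables, with mean $(1-\lambda)\delta_K(0)$.
  By~\eqref{eq:large} and Hoeffding's inequality, the event
  \begin{equation}
    \label{eq:typical}
    \big|\delta_K(\lambda)-(1-\lambda)\delta_K(0)\big|\ \le\ 0.01
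    \qquad\text{for all } K\in\K,\ \lambda\in\{0.8,\,0.9\}
  \end{equation}
  fails with probability at most
  $4\binom N2\exp(-2\cdot10^{-4}\cdot d/40)\le2N^2\exp(-d/200000)$. We
  show that \eqref{eq:typical} implies the assertion.

  First let $K=K_{t,r}$ with $r>t$. On $K$ we have $z^{t-1}=1$ and
  $z^t=0$. Since $v$ is $t$-ready, $0.79\le\delta_K(0)\le1$, and
  \eqref{eq:typical} yields
  \begin{equation}
    \label{eq:clock}
    \delta_K(0.8)\ \ge\ 0.148\ >\ \tfrac18\ ,\qquad
    \tfrac1{16}\ <\ 0.069\ \le\ \delta_K(0.9)\ \le\ 0.11\ <\ \tfrac18\ .
  \end{equation}
  Hence there is a smallest $\lambda^\star$ with
  $\mu(v(\lambda^\star),K_{t,t+1})\le1/8$, and $0.8<\lambda^\star\le0.9$.
  For $\lambda<\lambda^\star$, the vertex $v(\lambda)$
  satisfies~\eqref{eq:future}: for $r=t+1$ by the choice of
  $\lambda^\star$, and for $r\ge t+2$ by~\eqref{eq:clock}. It also
  satisfies~\eqref{eq:past}, because $v$ does and $z^t$ vanishes on every
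  $K_{s,t}$. So $w:=v(\lambda^\star)$ is the first vertex of the path
  outside $R_t$.

  For every $K\in\K$, we have
  $\delta_K(\lambda^\star)\le\delta_K(0.8)\le0.21$, so $w$ is as close to
  $z^t$ as required. To see that $w\in R_{t+1}$, we check three kinds of
  conditions.
  \begin{enumerate}
  \item For $r>t+1$, we have $z^t=1$ on $K_{t+1,r}$. Thus
    $\mu(w,K_{t+1,r})\ge0.79>\theta_{t+1,r}$.
  \item We have $\mu(w,K_{t,t+1})\le1/8=\theta_{t,t+1}$ by the choice of
    $\lambda^\star$.
  \item For $s<t$, both $z^{t-1}$ and $z^t$ vanish on $K=K_{s,t+1}$. Since
    $v$ is $t$-ready, this gives $\delta_K(0)\le0.21$, and so
    \[
    \mu(w,K)\ \le\ \delta_K(0.8)\ \le\ 0.2\cdot0.21+0.01\ =\ 0.052
    \ <\ \tfrac1{16}\ =\ \theta_{s,t+1}\ .
    \]
  \end{enumerate}
  Hence $w$ is $(t+1)$-ready.
\end{proof}

Chaining these phases together gives the lower bound.

\begin{theorem}
  \label{thm:lower}
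  For every sufficiently large $d$, there are an AUSO of the $d$-cube and
  a start vertex from which \RE\ takes an expected number of at least
  \[
  \exp\big(d/10^6\big)
  \]
  pivot steps.
\end{theorem}

\begin{proof}
  We start at $z^0$. This vertex is $1$-ready, since $z^0=1$ on every
  $K_{1,r}$. By Lemma~\ref{lem:phase} and the strong Markov property, the
  walk visits all of the disjoint sets $R_1,\dots,R_N$, except with
  probability at most
  \[
  2N^3\exp(-d/200000)\ =\ O\big(\exp(-2d/10^6)\big)\ .
  \]
  For large $d$, this is less than $1/2$. The expected number of steps is
  then at least $(N-1)/2\ge\exp(d/10^6)$.
\end{proof}

\section{Conclusion}

Theorems~\ref{thm:general} and~\ref{thm:tight} show that, in the worst
case over all simple $d$-polytopes, \RE\ visits an expected fraction
$\Theta(\log d/d)$ of the vertices. Only the leading constant, which lies
between $1$ and $e$ for the natural logarithm, is left open. By
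Theorems~\ref{thm:cube} and~\ref{thm:lower}, the worst case on abstract
cubes is $2^{\Theta(d)}$, but the two bases are far apart, and we do not
know the right one. The proof of the upper bound uses the unique sink
property of proper faces only through the $h$-vector, so there may be room
below $5/4$.

We do not claim that the orientations of Section~\ref{sec:lower} come from
linear programs. Our results thus leave open whether \RE\ takes $2^{o(d)}$
steps on combinatorial $d$-cubes with a \emph{linear} objective function.
By Theorem~\ref{thm:lower}, a proof of such a bound would have to use more
than acyclicity and unique sinks.

\end{document}
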